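# O-minimality of Mellin and Laplace integrals of subanalytic functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an o-minimal expansion of the real field that defines every parametric integral $\int a\,e^{g}f_1^{s_1}\cdots f_k^{s_k}\,dy$ with globally subanalytic data, jointly in the parameters and the exponents. The number of variables is arbitrary, the phase and the exponents may be unbounded, and no nondegeneracy is assumed.

## 1. Introduction

This paper shows that all real Mellin and Laplace transforms of globally subanalytic functions are definable in a single o-minimal structure. Throughout, *subanalytic* means definable in $\mathbb R_{\rm an}$. A function is *constructible* if it is a polynomial in subanalytic functions and their logarithms. We study the integrals

$$I(x,s)=\int_{\mathbb R^n}a(x,y)\,e^{g(x,y)}\prod_{j=1}^k f_j(x,y)^{s_j}\,dy,\tag{1.1}$$

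where $a,g,f_j$ are subanalytic, $f_j>0$ and $s\in\mathbb R^k$.

When $g=0$ and $s=0$, the integral is constructible [LR98, CLR], and constructible functions are stable under integration [CM]. Cluckers, Comte, Miller, Rolin and Servi [CCMRS] found a stable class containing the oscillatory factors $e^{ig}$. Mellin transforms were added in [CCRS, CCS]. These later results describe the integrals and their asymptotics, but do not give finiteness theorems for systems of equations between them. With oscillatory factors no such theorem can hold. With real factors one can ask for o-minimality.

Van den Dries [vdD] asked in 1997 whether parametric integrals of definable functions are definable in a larger o-minimal structure. He noted that nothing of this kind was known for $\mathbb R_{\rm an,exp}$. We give a positive answer for all integrands of the form (1.1). The question for arbitrary $\mathbb R_{\rm an,exp}$-definable integrands is not settled here.

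Some special cases are known. The Pfaffian closure [Sp] contains primitives that have no further parameters. The structure of van den Dries and Speissegger [DS] contains multisums in nonsingular directions, hence the Gamma function and certain partition functions [PS, GRV]. Two integrals with analytic $h$ show why more is needed:

$$\int_0^1e^{-\lambda t}h(t)\,dt,\qquad \int_q^1t^{-s-1}h(t)\,dt=\sum_n h_n\frac{1-q^{\,n-s}}{n-s}.$$

The asymptotic series of the first is usually not summable, since $h$ need not continue along the positive axis. The second must be controlled as $s$ crosses infinitely many resonances while $q\to0$ at an unrelated rate.

We first use the preparation theorem to reduce (1.1) to integrals over polytopes. We then treat arbitrary systems of equations in these integrals by asymptotic expansions on thin layers in the complex domain.

The second step borrows several ideas. Nested domains and Phragmén–Lindelöf estimates for functional cochains come from Ilyashenko's work on Dulac's problem [Il]; see also Écalle [Ec]. Expansions on nested domains are also used in the recent preprint [OAI] on limit cycles. Proposition 5.6 is a variant of the relative Watson lemma [MR], and Lemma 6.2 follows the Tschirnhaus induction of [BM, RSW]. We prove the versions that we need.

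## 2. Notation, main results and layout

**Theorem 2.1.** *There is an o-minimal expansion $\mathbb R_{\rm ML}$ of $\mathbb R_{\rm an,exp}$ such that, for every integral (1.1), the set of $(x,s)$ where it converges absolutely is definable, and $I$ is definable on that set.*

**Corollary 2.2.** *Let $I_1,\dots,I_N$ be of the form (1.1), and let $\Psi$ be definable in $\mathbb R_{\rm an,exp}$. Within the locus of convergence, the set $\{\Psi(x,s,I_1,\dots,I_N)=0\}$ has finitely many connected components. If some of the variables are fixed, the number of components is bounded independently of their values.*

The theorem covers the following functions in all their real arguments at once, wherever the usual integrals converge:

- the incomplete Beta and Gamma functions;
- the functions of Gauss, Kummer and Lauricella;
- Euclidean Feynman integrals, with variable dimension and exponents;
- the norms $\|f(x,\cdot)\|_{L^p}$ of a subanalytic family, as functions of $(x,p)$.

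We now describe the generators of the structure.

**Definition 2.3.** Fix rational vectors $\alpha_i,\beta_l$, where the $\alpha_i$ include all the $\pm$ coordinate vectors. Fix $\varepsilon\in\{0,\pm1\}$ and a real power series $A$ converging near the closed unit polydisc. Put $P_r=\{v=(v_0,\dots,v_k):\alpha_i\cdot v\le r_i\}$. The associated *toric integral* is

$$J(s,r,c)=\int_{P_r}\exp(\varepsilon e^{v_0}+s\cdot v)\,A(c_1e^{\beta_1\cdot v},\dots,c_Ne^{\beta_N\cdot v})\,dv.$$

It is defined where all $|c_le^{\beta_l\cdot v}|<1$ on $P_r$ and, if $\varepsilon\ne0$, also $e^{v_0}>C(1+|s|)$ on $P_r$. The constant $C$ depends only on the $\alpha_i$ and is chosen in Section 7.

The domain of $J$ is open, and $J$ is continuous on it. Finitely many hyperplanes in $r$ cut the domain into open *chambers*. On each chamber the combinatorics of $P_r$ and of its slices $v_0=\text{const}$ is fixed, and $J$ is analytic.

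Let $\mathbb R_{\rm ML}$ be the expansion of $\mathbb R_{\rm an,exp}$ by all toric integrals.

**Proposition 2.4.** *The integrals (1.1) and their loci of absolute convergence are definable in $\mathbb R_{\rm ML}$.*

Consider the ring of functions on $\mathbb R^n$ generated by the analytic $\mathbb R_{\rm an,exp}$-definable functions and by all $(\partial^\alpha J)\circ\varphi$, where $\varphi$ is an analytic $\mathbb R_{\rm an,exp}$-definable map from $\mathbb R^n$ into a chamber. Let $\mathfrak F_n$ be its localization at the nowhere vanishing elements.

**Theorem 2.5.** *A system of $n$ equations in $\mathfrak F_n$ has finitely many nonsingular solutions.*

*Proof of Theorem 2.1.* We use the following theorem of Lion [Li], which rests on Wilkie's theorem of the complement [Wi]. Let $\mathfrak F_n$ be rings of analytic functions on $\mathbb R^n$ that contain the affine functions and are stable under partial derivatives, affine substitutions and inversion of nowhere vanishing elements. If every square system has finitely many nonsingular solutions, then these rings generate an o-minimal structure.

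By Theorem 2.5 this applies to our rings. The resulting structure contains $\mathbb R_{\rm an,exp}$. Up to a nowhere dense set, each chamber is a finite union of open analytic cells [DM], and these are analytic definable images of Euclidean space. So each $J$ is definable, by continuity. Now apply Proposition 2.4. ∎

Section 3 proves Proposition 2.4. Section 4 sets up the complex domains, and Section 5 proves a leading term theorem for functions with expansions on them. Section 6 uses that theorem to solve equations. Section 7 shows that toric integrals have the required expansions, and Section 8 proves Theorem 2.5.

**Conventions for Sections 4–8.** We work in an $\aleph_1$-saturated nonstandard extension. Functions are standard unless they involve a displayed nonstandard parameter. The letters $C,\epsilon,\delta$ denote positive standard constants. We write $A\lesssim B$ or $A=O(B)$ for $|A|\le C|B|$, and $A\ll B$ or $A=o(B)$ when the ratio is infinitesimal. "Bounded" means $O(1)$.

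Our estimates are made on countable intersections of standard sets. An estimate that holds at every point of such a set holds, with one constant, on a standard set containing it. We call this *overspill*, and apply it to finitely many estimates at a time.

## 3. Reduction to toric integrals

A *power product* on $X\times(0,\infty)^k$ is a function $c(x)w^\beta$, with $c$ subanalytic and $\beta\in\mathbb Q^k$. A *slab* is a set $\{C^{-1}\le c(x)w^\beta\le C\}$ with $\beta\ne0$. Given finitely many slabs, a *region* is obtained by choosing one side of each. In the coordinates $\log w$, the fibres of a region are open polyhedra with rational normals.

**Lemma 3.1.** *Let $\mathcal F$ be a finite set of subanalytic functions on $X\times(0,\infty)^k$, and let $\epsilon>0$. After a finite partition of $X$, there are finitely many slabs such that, on each region, every $f\in\mathcal F$ has the form $f_0(x)w^\beta U(\mu)$. Here $\mu$ is a tuple of power products bounded by $1$ on the region, and $U$ is holomorphic, with $|U-1|<\epsilon$, near the closed unit polydisc.*

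*Proof.* We use induction on $k$ and write $w=(w',w_k)$. The preparation theorem [LR97], in the form of [CCMRS, Definition 3.4 and Remark 3.12], gives a finite partition into cells of two kinds.

On a cell of the first kind, $w_k$ is comparable to a subanalytic function of $(x,w')$. These are the graphs and the cells with nonzero centre. On a cell of the second kind, the desired form holds for the single variable $w_k$, with parameters $(x,w')$ and with $\epsilon/3$ in place of $\epsilon$.

Apply the induction hypothesis to all functions of $(x,w')$ that occur, including the cell boundaries and the characteristic functions of the bases. Over each resulting region, the boundaries and the cells of the first kind lie in slabs. Add these slabs. Each new region then lies in one cell of the second kind. If the units from the induction are close enough to $1$, substituting them preserves convergence and the bound on $U$. ∎

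Since $\log U$ is again holomorphic, a constructible function can be written on each region as a finite sum of terms

$$\rho_0(x)\,w^\beta(\log w)^\kappa A(\mu),\tag{3.1}$$

with $\rho_0$ constructible. After rescaling, we may assume $|\mu_l|<1$ on the closure of each fibre of the region.

*Proof of Proposition 2.4.* Restrict the integration to the set where $|y|,|a|,|g|,f_j^{\pm1}\le R$, with $R$ a new parameter. Letting $R\to\infty$, for $a$ and for $|a|$, recovers both the integral and its locus of convergence. So we may assume that these functions are bounded on each fibre of the support of $a$.

We let the exponents be subanalytic functions of $x$, and consider three types of integrals:

$$\mathrm M_k:\ \int a\,w^s,\qquad \mathrm L_k:\ \int a\,e^{t}w^s,\qquad \mathrm N_k:\ \int a\,e^{\pm t}t^{s_0}w^s .$$

Here $t$ and $w=(w_1,\dots,w_k)$ are subanalytic functions of $(x,y)$, with $w_j>0$. Put $\Sigma=1+|s_0|+|s|$, where $s_0=0$ in the first two types. In $\mathrm N_k$ we require $t\ge\Sigma$. We prove definability in the order $\mathrm M_0,\mathrm L_0,\mathrm N_0,\mathrm M_1,\dots$. Type $\mathrm M_0$ is constructible.

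Push the measure $a\,dy$ forward by $w$, or by $(t,w)$. By [CLR], the image has a constructible density outside a subanalytic set with nowhere dense fibres. We always include the characteristic function of this exceptional set when applying Lemma 3.1. Over a region, the integral is then a sum of toric integrals and their $s$-derivatives, by (3.1). In the presence of a factor $e^{\pm t}$, this requires $t\ge C\Sigma$ with $C$ large.

*Type $\mathrm M_k$.* Only the slabs remain. On a slab, $c(x)w^\beta=U$ with $\log U$ subanalytic, and we may assume $\beta_1\ne0$. Eliminating $w_1$ gives an integral of type $\mathrm L_{k-1}$, multiplied by a function of $x$ definable in $\mathbb R_{\rm an,exp}$.

*An absorption step.* Consider a slab $c(x)t^{\beta_0}w^\beta=U$ with $\beta_1\ne0$, and suppose $t\ge C\Sigma$ on it. After eliminating $w_1$, the logarithm of the non-subanalytic factor is

$$\pm t+s_0'\log t+s_1'\log U+\sum_{j\ge2}s_j'\log w_j,\qquad |s'|\le C_0\Sigma,$$

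up to a function of $x$. For large $C$, the equation

$$\pm h+(s_0'/t)\log(1+h)=(s_1'/t)\log U$$

has a small subanalytic solution $h$. With $\tilde t=t(1+h)$, the first three terms become $\pm\tilde t+s_0'\log\tilde t$. So the integral over this slab has type $\mathrm N_{k-1}$.

*Type $\mathrm L_k$.* Apply Lemma 3.1 with parameters $(x,t)$. Then prepare, with respect to $t$, all functions of $(x,t)$ that occur. Graph cells contribute integrals of type $\mathrm M_k$.

On any other cell, with centre $\theta(x)$, factor out $e^{\theta(x)}$ and rename $|t-\theta(x)|$ as $t$. After enlarging the slabs, they have the form used in the absorption step, and the density has the form (3.1) in $(t,w)$ outside them. This settles the part $t\ge C\Sigma$.

On the part $t\le C\Sigma$, absorb $e^{\pm t}$ into $a$ if $|s|\le1$. Otherwise absorb the subanalytic function $e^{\pm t/s_j}$ into $w_j$, where $|s_j|$ is maximal. The result has type $\mathrm M_k$.

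*Type $\mathrm N_k$.* Apply Lemma 3.1 to the variables $(t,w)$. Where $\Sigma\le t\le C\Sigma$, and on slabs involving $t$ alone, $t$ is comparable to a subanalytic function of $x$. These parts have type $\mathrm L_k$. The absorption step handles the other slabs. ∎

## 4. Levels and their complex neighbourhoods

Call a real linear form *positive* if its last nonzero coefficient is positive.

**Definition 4.1.** A *frame* has *levels* $\Lambda_1,\dots,\Lambda_m$, with $m\ge1$, and a tuple $u$ of *small variables*. Put $L_j=\log\Lambda_j$. Each level is either *free* or *bound*. A bound level comes with a relation

$$L_j=\ell_j(\Lambda_1,\dots,\Lambda_{j-1})+\lambda_j(u),$$

where $\lambda_j$ is affine and $\ell_j$ is a positive linear form. For bound $i<j$ we require $\ell_j-\ell_i$ to be positive.

The *real points* of the frame are the solutions with $1\ll\Lambda_1\ll\dots\ll\Lambda_m$ and $|u|\le\rho+o(1)$. The standard radius $\rho$ may be decreased finitely many times.

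A *monomial* is a function $e^{\ell(\Lambda)}$ with $\ell$ linear. Its *level* is the last index occurring in $\ell$. Monomials are totally ordered by their size at real points. We put $q_j=e^{-\Lambda_j}$.

We need curves through all real points along which the levels separate in a controlled way. Introduce $L_0=\tau$, $\Lambda_0=e^\tau$, the *gaps* $\Delta_j=L_j-L_{j-1}$, and the increasing sequence

$$S_{2i}=\Lambda_i,\qquad S_{2i-1}=\Lambda_{i-1}+L_i .$$

For bound $j$, let $i<j$ be the largest index that is bound or occurs in $\ell_j$. The gaps $\Delta_{i+1},\dots,\Delta_j$ form a *block*. Their sum $L_j-L_i$ depends only on $u,\Lambda_1,\dots,\Lambda_i$, and it is $\sim a\Lambda_k$ for some $k\le i$ and $a>0$.

In each block, let one gap be determined by this sum. Prescribe each of the others by

$$\Delta=\kappa a\,e^{b}S_{l-1}^{1-\vartheta}S_l^{\vartheta},\qquad 1\le l\le2k,\quad 0\le\vartheta\le1 .$$

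The numbers $\kappa$ of a block must be at least $1/4m^2$ and have sum at most $1-1/2m$. Prescribe each gap outside the blocks by $\Delta=\kappa e^{b+\tau}$, with $\kappa\ge1$.

Each prescribed gap has its own variable $b$. All the other choices form a *label* $\theta$, which may be nonstandard. The levels are now explicit analytic functions of $\tau$ and $w=(b,u)$.

Every real point is obtained with $b=0$ and $\tau\gg1$. Indeed, take $e^\tau$ much smaller than all the gaps, and let the largest gap of each block be the one determined by the sum.

Write $'=\partial_\tau$ and $\omega_j=L_j'$.

**Lemma 4.2.** *At a real parameter $z_0$ with $\tau\gg1$ and $|w|\le\rho+o(1)$,*

$$e^\tau\lesssim\Delta_j\lesssim\Delta_j'\le\Delta_j^C,\qquad \Delta_j'\lesssim\Delta_j\omega_{j-1},\qquad \partial_w\Delta_j=O(\Delta_j').$$

*In particular $L_j\lesssim\omega_j\le L_j^C$. On a complex polydisc of radius $O(1/\omega_j)$ around $z_0$, we have $d\Delta_i=d\Delta_i(z_0)+o(\Delta_i')$ for all $i\le j$.*

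*Proof.* We use induction on the gaps. Those outside the blocks are immediate.

In a block, the induction hypothesis gives $1\lesssim S_l'/S_l\lesssim\min(S_{l-1}^C,\omega_k)$ for $l\le2k$. This proves the real estimates for prescribed gaps. Since $S_{2k-1}\ll\Lambda_k$, such a gap is $o(\Lambda_k)$ unless $l=2k$ and $\vartheta=1-o(1)$. So its derivative is at most $(\kappa e^b+o(1))a\Lambda_k\omega_k$. The remaining gap is therefore $\asymp\Lambda_k$, with derivative $\asymp\Lambda_k\omega_k$.

On the polydisc, $d\log S_l$ is constant up to $o(S_l'/S_l)$. For even $l$ this is the induction hypothesis. For $S_{2h-1}$ there are two cases. If $\omega_{h-1}\ll\omega_j$, both summands and their differentials are nearly constant. Otherwise $L_h\lesssim\omega_j\ll\Lambda_{h-1}$, and the second summand is negligible, as is its differential.

The logarithm of a prescribed gap $\Delta_i$ thus varies by $O(1/\Delta_i)=o(1)$, which proves the last assertion for it. For the remaining gap, $\Lambda_k\omega_k\lesssim\omega_j$, so each term in its definition has nearly constant differential. ∎

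Within a block, the free $L_i$ are independent affine functions of the prescribed gaps. Solving block by block gives the following.

> **(4.1)** Small variations of $u$ and of the free $L_i$ with $i\le j$ can be prescribed at will by varying $b$. The variation of $b$ is at most $\omega_j^C$ times as large.

**Definition 4.3.** The *tube* $\mathbf T$ consists of the complex parameters with

$$\operatorname{Re}\tau\gg1,\quad 0\le y:=\operatorname{Im}\tau\ll1,\quad |\operatorname{Re}w|\le\rho+o(1),\quad \operatorname{Im}w=o(y).$$

On $\mathbf T$, the quantities $\omega_j$ and $\Delta_j'$ are evaluated at the real part $z_0$. Put $t_j=(\pi/2-\operatorname{Im}L_j)/y$ if $y\omega_j\le2$, and $t_j=-\infty$ otherwise. Let $\Omega_0=\mathbf T$ and

$$\Omega_j=\{t_j>0,\ \operatorname{Re}\Lambda_j\gg\operatorname{Re}\Lambda_{j-1}+|\Lambda_j|^{1/2}\}.$$

The *zones* are $Z_m=\Omega_m$ and $Z_j=\Omega_j\cap\{t_{j+1}\le o(1)\}$. The *collars* are $C_j=\Omega_j\cap\{t_j=o(1)\}$.

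Let $j^+$ be the first bound index after $j$. Put $W_j=|e^{L_{j^+}}|$ if $j^+$ exists and $\ell_{j^+}$ involves only $\Lambda_1,\dots,\Lambda_j$. Otherwise put $W_j=\infty$.

**Lemma 4.4.**

1. *If $t_j\ge\epsilon$, the point lies in $\Omega_j$. If $t_j\ge-C$, then $t_{j-1}\gg1$. If $t_j=O(1)$, then $\operatorname{Re}\Lambda_{j-1}\ll y|\Lambda_j|$. Hence the $\Omega_j$ decrease, the zones cover $\mathbf T$, and $C_j=Z_j\cap Z_{j-1}$.*
2. *On $\Omega_j$ we have $W_j\gg|\Lambda_j|$, and $W_j\gtrsim|\Lambda_{j+1}|$ if $y\omega_{j+1}\lesssim1$. On $Z_j$ we have $\log(1/y)\ll W_j$.*
3. *On $\Omega_j$ we have $\log W_j\gg L_j(z_0)$ if $L_{j+1}(z_0)\gg L_j(z_0)$. We have $\log W_j\ge L_{j+1}(z_0)/2$ if $\operatorname{Im}L_j\le\pi/4$.*

*Proof.* Part (1) follows from $\operatorname{Im}\Delta_j\sim y\Delta_j'$, from $1\ll\Delta_j'\ll e^{\Delta_j}$, and from $\omega_j\le L_j^C$.

For (2) and (3), suppose $W_j<\infty$, and let the block of $j^+$ have sum $\sim a\Lambda_k$. If $y\omega_k\ll1$, every gap of this block is asymptotic to its value at $z_0$. Otherwise

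$$\log W_j\gtrsim\operatorname{Re}\Lambda_k\ge|\Lambda_k|^{1/2}\gg\omega_k\gtrsim1/y,$$

and $1/y\gtrsim L_i(z_0)$ whenever $y\omega_i\lesssim1$. In either case we obtain the first sentence of (2) and the first sentence of (3).

On $Z_j$ we have $1/y\lesssim\omega_{j+1}\le|\Lambda_j|^C$, which finishes (2). If $\operatorname{Im}L_j\le\pi/4$, the leading term of $\ell_{j^+}$ has argument at most $\pi/4$, which finishes (3). ∎

## 5. Expansions and leading terms

### 5.1. Charts

Solving equations will express some small variables in terms of the others. The solution is a different function in each zone.

**Definition 5.1.** A *chart* $M$ consists of a frame, a splitting $u=(u',u'')$, and maps $\iota,\iota_0,\dots,\iota_m$ with values in $u''$-space, subject to the following conditions.

- **(M1)** The map $\iota_0$ is real analytic in $u'$, with $\iota_0(0)=0$. The map $\iota$ is smooth on the tube in the variables $(\tau,b,u')$ and is real at real points. We pull back the sets of Definition 4.3 along the graph $u''=\iota$.
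- **(M2)** The map $\iota_j$ is smooth on $Z_j$. It equals $\iota$ where $t_j\ge1$, and equals $\iota+O(q_j^\delta)$ elsewhere. All of $\iota,\iota_j$ are $\iota_0+o(1)$ in the $C^1$ norm, and $\bar\partial\iota_j=O(e^{-\epsilon W_j})$.
- **(M3)** Let $x_j$ consist of $u'$ and the free $\Lambda_i$ with $i\le j$. The graph of $\iota_j$ is locally given by an equation $u''=\varphi_j(x_j)$. The components of $(\iota_m,\dots,\iota_0)$ are chains in $\mathcal R_0$, as defined below.

The real points of $M$ are those on the graph of $\iota$. A frame with no $u''$ is a chart.

On $Z_j$ we evaluate the levels at $u''=\iota_j$. By (4.1), $x_j$ is a submersion there. We consider functions that are locally smooth functions of $x_j$, and write $D$ and $\bar D$ for their complex partial derivatives in these coordinates.

On $C_j$, the common components of $x_j$ and $x_{j-1}$ differ by $O(q_j^\delta)$. By (4.1), such a change is realized by moving $b$ within the collar. So a function of $x_{j-1}$ can be evaluated at those components of $x_j$, and we do this without comment.

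Let $Q_j$ denote $e^{-\Lambda_j}$, where for bound $j$ we express $\Lambda_j$ as a function of $x_{j-1}$. Then $Q_j\sim q_j$ on $C_j$. A function is *flat at level $j$* if it is $O(q_j^N)$ for every standard $N$.

**Definition 5.2.** Let $\mathcal A_0$ consist of the holomorphic functions of $u'$ near the real ball of radius $\rho$. A function $F$ of $x_j$ on $Z_j\cap\{y>0\}$ belongs to $\mathcal A_j$ if it satisfies three conditions.

1. All its derivatives are *$j$-moderate*, that is, $O(y^{-C}e^{C\operatorname{Re}\Lambda_j})$.
2. All its derivatives that involve some $\bar D$ are $O(e^{-\epsilon W_j})$.
3. It has an *expansion* $\sum_{c\in E}Q_j^cF_c$, with $F_c\in\mathcal A_{j-1}$ and $E\subset\mathbb R$. This means that, for each $N$, the set $E\cap(-\infty,N]$ is finite, and $F-\sum_{c\le N}Q_j^cF_c$ is $O(q_j^N)$ on $C_j$ together with all its derivatives.

The constants may depend on the derivative and on $N$, but the radius $\rho$ may not.

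Let $\mathcal R_j$ consist of the real analytic functions $F$ on the real points of $M$, equipped with a *chain* $F_m,\dots,F_j$. Here $F_k\in\mathcal A_k$, and:

- $F_m$ is the holomorphic extension of $F$;
- for $k>j$, $F_k$ has an expansion with exponents $\ge0$ and constant coefficient $F_{k-1}$;
- all derivatives of all the $F_k$ are $j$-moderate, or bounded if $j=0$.

**Lemma 5.3.** *Let $G\in\mathcal R_0^N$, and let $\Psi$ be smooth, with holomorphic derivatives $\partial^\alpha\Psi$. Assume that all $(\partial^\alpha\Psi)(G_{j-1})$ belong to $\mathcal A_{j-1}$. Assume also that at points of $C_j$, on the segment $[G_{j-1},G_j]$, all derivatives of $\Psi$ are $O(e^{o(\operatorname{Re}\Lambda_j)})$ and all derivatives of $\bar\partial\Psi$ are flat. Then every $(\partial^\alpha\Psi)(G_j)$ has an expansion at level $j$.*

*Proof.* The difference $G_j-G_{j-1}$ has an expansion with positive exponents. Finite sums of these exponents form a locally finite set. Insert the expansion into Taylor's formula with integral remainder. The antiholomorphic terms are flat. The remainder can be differentiated, and has arbitrarily high order in $q_j$. ∎

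On $C_j$, a $(j-1)$-moderate function is $O(e^{o(\operatorname{Re}\Lambda_j)})$, so expansions can be multiplied. The argument of Lemma 5.3 also applies to the exponential of an expansion with positive exponents. Induction on the levels, starting from (M3), now gives:

- monomials of level $j$ belong to $\mathcal R_j$, with the evident chains;
- a bound level $\Lambda_j$ belongs to $\mathcal R_{j-1}$;
- $\mathcal A_j$ and $\mathcal R_j$ are rings stable under $D$.

### 5.2. Phragmén–Lindelöf estimates

A *line* is given by a label and an equation $(b,u')=w_0+v(\tau-\tau_0)$, with $w_0,\tau_0,v$ real and $v$ infinitesimal. It is *horizontal* if $v=0$. Every point of the tube lies on a line. Horizontal lines stay in the tube as $\operatorname{Re}\tau\to\infty$. The others are used only for $\tau-\tau_0=O(1)$.

Let $F\in\mathcal R_j$. By overspill, $F_k-F_{k-1}=O(q_k^\delta)$ on $\Omega_k\cap\{t_k\le2\epsilon\}$. Glue the chain with cutoffs that vary only where $\epsilon\le t_k\le2\epsilon$, for $k>j$, and reflect in the real axis. This gives a function $\tilde F$ on $\Omega_j\cup\overline{\Omega_j}$, where the bar denotes reflection. Along lines,

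$$\bar\partial\tilde F=O(e^{-\epsilon\mathcal W}),\qquad
\mathcal W=\begin{cases}\operatorname{Re}\Lambda_{j+1}+|\Lambda_{j+1}|/\omega_{j+1}&\text{on }\Omega_{j+1},\\ W_j&\text{elsewhere.}\end{cases}\tag{5.1}$$

Indeed, where a cutoff varies we have $t_{j+1}\ge\epsilon$, so $\operatorname{Re}\Lambda_k\gtrsim\mathcal W$. The other errors are covered by Lemma 4.4(2). In particular $\bar\partial\tilde F$ is flat at level $j$. Explicit functions of the levels, used as multipliers below, are evaluated on the similarly glued $u''$ and also satisfy (5.1).

Moreover $\tilde F=O(e^{C\operatorname{Re}\Lambda_j})$. To remove the factor $y^{-C}$, work on the disc $|\xi|\le1$, where $\xi=\omega_j(\tau-\tau_0)$. Subtract the Cauchy transform of $\bar\partial\tilde F$, multiply by $(1-\xi^2)^C$, and apply the maximum principle.

**Lemma 5.4.** *Let $j\ge1$, and let $H$ be such a glued function, possibly multiplied by $L_j^{-C}e^{-C\Lambda_{j-1}}$.*

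*(a) If $H$ is bounded on $C_j$, it is bounded on $\Omega_j$.*

*(b) Suppose that on each standard horizontal line $H$ stays bounded as $\tau\to+\infty$ through real values, with a bound that may depend on the line. Then $|H|\le e^{o(\operatorname{Re}\Lambda_j)}$ on $\Omega_j$.*

*Proof.* The domains on lines considered here have infinitesimal area. So a function with bounded $\bar\partial$ becomes holomorphic after a correction of size $o(1)$.

The vertical sections of these domains have length at most $(\alpha+o(1))/\omega_j$, where $\alpha=\pi$, or $\alpha=\pi/2$ for the upper half. Fix a point where $\operatorname{Re}L_j=L$. By the Ahlfors–Carleman estimate [GM, Chapter IV], the section over a real point where $L_j=L^*$ has harmonic measure

$$O\big(\exp(-(\pi/\alpha-o(1))\,|L^*-L|)\big).$$

On that section $\log^+|H|\lesssim e^{L^*}$. Since $L_j'\gtrsim L_j$, the sections $L^*=L/4$ and $L^*=4L$ lie at distance $O(1)$. The first contributes $o(1)$ for both values of $\alpha$, and the second does so for $\alpha=\pi/2$. We obtain two principles.

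(i) On any line, bounds on the real axis and on the upper boundary give a bound in between.

(ii) On a horizontal line, a bound on the upper boundary gives a bound on the real axis, provided that the function has some finite, possibly nonstandard, bound on the domain.

For (a), overspill shows that $H$ is bounded on $\Omega_j\cap\{t_j\le\epsilon\}$. On $\{t_j\ge\epsilon\}$ we have $\operatorname{Re}(\Lambda_je^{\epsilon\tau/2})\gtrsim|e^{\epsilon\tau/2}|\operatorname{Re}\Lambda_j$. Apply (ii) to $H\exp(-\kappa\Lambda_je^{\epsilon\tau/2})$, let $\kappa\to0$, and then apply (i).

For (b), take the boundary $\operatorname{Re}\Lambda_j=R(\operatorname{Re}\Lambda_{j-1}+|\Lambda_j|^{1/2})$, with $R$ standard and large. For a large standard $R'$, the function $H\exp(-R'(\Lambda_{j-1}+\Lambda_j^{1/2}))$ is bounded on this boundary. By transfer and (i), it has a finite bound on each horizontal line. Apply (ii), and then (i). ∎

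For $F\in\mathcal R_j$, put

$$c_j(F)=\sup\{c\in\mathbb R:F=O(q_j^c)\text{ at real points}\}.$$

**Proposition 5.5.** *Let $F\in\mathcal R_j$, and let $E$ be the set of exponents in the expansion of $F_j$.*

1. *We have $c_j(F)\in E\cup\{\infty\}$, and the coefficients with exponent less than $c_j(F)$ are flat on $C_j$.*
2. *If $c\le c_j(D^\alpha F)$ for all $\alpha$, the chain of $q_j^{-c}F$ extends to a chain in $\mathcal R_{j-1}$.*

*Proof.* By Lemma 5.4(b), $\tilde F=O(q_j^{c})$ on $\Omega_j$ for every $c<c_j(F)$. Suppose that the least exponent $e$ is less than $c_j(F)$. Its coefficient $F_e$ is then $O(q_j^\delta)$ on $C_j$, hence on $\Omega_j\cap\{t_j\le\epsilon\}$ by overspill.

On a line, take a disc centred at a point of $C_j$ on which $t_j$ ranges over $[-\epsilon,\epsilon]$. By Lemma 4.4, on this disc

$$\log|F_e|\le o(y|\Lambda_j|),\qquad \bar\partial F_e=O(e^{-\epsilon'|\Lambda_j|}).$$

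On a fixed proportion of its boundary, $\log|F_e|\le-\epsilon'y|\Lambda_j|$. The two-constants theorem gives $|F_e|\le e^{-\epsilon''y|\Lambda_j|}$ at the centre. This is flat, because $\operatorname{Re}\Lambda_j\ll y|\Lambda_j|$ there.

Delete this term and repeat. If $c_j(F)$ were finite and not in $E$, we would get $F_j=O(q_j^{c_j(F)+\delta})$ on $C_j$. Lemma 5.4(a) would then contradict the definition of $c_j(F)$. This proves (1).

For (2), apply (1) to every $D^\alpha F$. It allows us to delete all terms with exponent less than $c$. Then $G=q_j^{-c}F$ has nonnegative exponents, and we take its constant coefficient as $G_{j-1}$.

On $C_j$, each derivative of $G_j$ is $O(L_j^Ce^{C\Lambda_{j-1}})$, and is bounded if $j=1$. Lemma 5.4(a) extends these bounds to $\Omega_j$. They imply $(j-1)$-moderation, since $L_j\lesssim1/y$ there. ∎

The next proposition excludes sizes strictly between two consecutive levels.

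**Proposition 5.6.** *Let $F\in\mathcal R_j$ satisfy $c_j(F)=\infty$. If $j=m$, then $F=0$. If $j<m$, then $c_{j+1}(F)>0$.*

*Proof.* Put $\zeta_*=\Lambda_j-R\Lambda_{j-1}-R\Lambda_j^{1/2}$, with $R$ standard and large. Multiplying $F$ by $e^{-C\Lambda_j}$ affects neither conclusion. So we may assume that $\tilde F$ is bounded where $t_j>0$ and $\operatorname{Re}\zeta_*\ge0$. Fix a standard horizontal line. Until the last step, constants may depend on this line.

*The basic step.* We use several functions $\zeta$, starting with $\zeta_*$. For each of them, $(\log\zeta)'$ is nearly constant on vertical sections of the component of $\{\operatorname{Re}\zeta>0\}$ that contains the real ray, and $\tilde F$ is bounded on that component. Let $U$ be its part with $\operatorname{Re}\tau\ge\tau_0$, and put $\zeta_0=\zeta(\tau_0)$.

Suppose that $F$ decays on the real ray faster than every power of $e^{-\zeta}$, and that

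$$N\operatorname{Re}\zeta\le\epsilon\mathcal W/2\quad\text{on }U.\tag{5.2}$$

Then $\tilde Fe^{N(\zeta-2\zeta_0)}$ has bounded $\bar\partial$ by (5.1), and is bounded on $\partial U$. Principle (i) shows that it stays bounded at infinity. The maximum principle gives

$$F(\tau)=O(e^{-N\zeta_0})\quad\text{when }\zeta(\tau)=3\zeta_0.\tag{5.3}$$

If $j=m$, then $\mathcal W=\infty$ and $N$ is arbitrary. So $F$ vanishes on every standard horizontal line, and $F=0$ by transfer. Assume from now on that $j<m$.

*Sizes on a standard line.* By induction, $S_{2h-1}\asymp\Lambda_{h-1}$, with comparable derivatives. Thus every gap, and every $L_i$ with $i\ge1$, is a function $\gamma$ of some *index* $k$. By this we mean

$$\gamma\asymp\Lambda_{k-1}^{1-\alpha}\Lambda_k^\alpha\quad(0<\alpha\le1),\qquad \gamma'/\gamma\asymp\omega_k,$$

with $\gamma\asymp e^\tau$ when $k=0$. The index of $L_i$ is less than $i$. These sizes are totally ordered. Hence either $\omega_{j+1}\asymp\omega_j$, or both $L_{j+1}\gg L_j$ and $\omega_{j+1}\gg\omega_j$.

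In the first case, start with $\zeta=\zeta_*$ and $\gamma=\Delta_{j+1}$.

In the second case, Lemma 4.4(3) gives (5.2) for $\zeta=\zeta_*$ and $N=\Lambda_j(\tau_0)^2$. So $F=O(e^{-\epsilon\Lambda_j^3})$. The same lemma next gives (5.2) for $\zeta=\Lambda_j^2$ and $N=\Lambda_{j+1}(\tau_0)^{1/4}$. Since $L_{j+1}'/L_{j+1}\lesssim\omega_j$, it follows that $F=O(\exp(-\Lambda_{j+1}^{2\kappa}))$ for some $\kappa\in(0,1)$. Now start with $\zeta=\Lambda_{j+1}^\kappa$ and $\gamma=(1-\kappa)L_{j+1}$.

*Iteration.* In both cases $\zeta\sim\Lambda_{j+1}e^{-\gamma}$ and $y\omega_{j+1}\lesssim1$ on $U$. Lemmas 4.2 and 4.4(2) give

$$\operatorname{Re}\zeta\lesssim\gamma'e^{-\gamma}\,\mathcal W,$$

with $\gamma$ evaluated at $\operatorname{Re}\tau$. If $\gamma$ has index $k$, then $\gamma'\le e^{2L_k}$ and $\gamma-2L_k$ is increasing. So we may take $N=\epsilon'e^{(\gamma-2L_k)(\tau_0)}$, and (5.3) yields

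$$F=O\big(\exp(-\epsilon''\Lambda_{j+1}e^{-2L_k})\big).$$

We can therefore repeat the step with $\gamma=3L_k$ and $\zeta=\Lambda_{j+1}e^{-\gamma}$. The new domain lies in $\Omega_j\cup\overline{\Omega_j}$ by Lemma 4.4(1).

The index decreases, so after finitely many steps $\gamma=3\tau$. Now $\gamma'=3$, and we may take $N=\epsilon'e^{3\tau_0}$. This gives $F=O(q_{j+1}^{\epsilon''})$, where the exponent $\epsilon''$ does not depend on the line. Lemma 5.4(b), at level $j+1$, completes the proof. ∎

**Theorem 5.7 (Leading terms).**

1. *Every nonzero $F\in\mathcal R_m$ equals $\mathfrak mG$, with $\mathfrak m$ a monomial, $G\in\mathcal R_0$ and $G_0\ne0$.*
2. *If $F\in\mathcal R_{k-1}$ and $\Lambda_k$ is free, then $D_{\Lambda_k}F_j=O(q_k^\delta)$ on $Z_j$ for $j\ge k$.*
3. *If $G\in\mathcal R_0$, then $G_j=G_0(u')+o(1)$ on $Z_j$, in the $C^1$ norm with respect to $(\tau,b,u')$.*
4. *If $F\in\mathcal R_j$ is bounded at real points, its chain extends to a chain in $\mathcal R_0$.*

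*Proof.* (1) By Propositions 5.5 and 5.6, the minimum $c=\min_\alpha c_m(D^\alpha F)$ exists and is finite. Then $q_m^{-c}F\in\mathcal R_{m-1}$, and one of its derivatives has $c_m=0$. By Proposition 5.6, this derivative has finite $c_{m-1}$. Continue downwards. At the end some derivative of $G$ has $c_1=0$, so $G_0\ne0$ by Lemma 5.4(a).

(2) The constant coefficient of $D_{\Lambda_k}F_k$ is zero. Apply Lemma 5.4(a).

(3) By (2) and the bound $d\Lambda_k=O(\omega_k\Lambda_k)$, we have $dG_j=D_{u'}G_j\,du'+o(1)$. So $\tilde G$ has bounded derivative. Moving vertically by an infinitesimal distance reaches $Z_0$, where $\tilde G=G_0$. Hence $G_j=G_0+o(1)$. The same argument applies to $D_{u'}G$.

(4) If $F\neq0$, then (1) and (3) give $F=\mathfrak mG$ with $\mathfrak m\lesssim1$. So in all cases every $D^\alpha F$ is bounded at real points. Apply Proposition 5.5(2) repeatedly with $c=0$. ∎

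In (1), the pair $(\mathfrak m,G_0)$ is determined by the relation $F=\mathfrak m\,(G_0(u')+o(1))$ at real points. The *order* of $F$ is the order of vanishing of $G_0$ at $0$. By (3) and Lemma 5.3, $\mathcal R_0$ is stable under substitution into real analytic germs.

## 6. Solving equations

**Lemma 6.1 (Restriction).** *Let $G\in\mathcal R_0$ satisfy $G_0(0)=0$ and $\partial_{u_1}G_0(0)\ne0$, where $u_1$ is one of the variables $u'$. Then $\{G=0\}$ is the set of real points of a chart $M'$ in which $u_1$ is moved to $u''$. Restriction maps $\mathcal R_j(M)$ into $\mathcal R_j(M')$.*

*Proof.* The glued function $\tilde G$ is $G_0+o(1)$ in $C^1$ on the tube. Solve $\tilde G=0$ for $u_1$ at real parameters. At a complex parameter in the tube, $\tilde G$ is $o(y)$ at the real solution over its real part. So there is a unique zero within $o(y)$ of that solution. This defines $u_1=h$, and hence the new $\iota$.

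On $Z_j$, the difference $G_j-\tilde G$ vanishes for $t_j\ge1$ and is $O(q_j^\delta)\ll y$ otherwise. So $G_j=0$ has a corresponding solution $u_1=h_j$, which defines the new $\iota_j$. Implicit differentiation gives (M1) and (M2). Since $D_{u_1}G_j$ is bounded away from zero, $h_j$ is also locally a function of the remaining coordinates $x_j'$.

We show by induction on $j$ that restriction maps $\mathcal A_j(M)$ into $\mathcal A_j(M')$. Conditions (1) and (2) of Definition 5.2 follow by implicit differentiation.

For the expansion, put $\eta=h_j-h_{j-1}$, where both terms are regarded as functions of $x_j'$ on the collar. Then $\eta$ and its derivatives are $O(q_j^{\delta})$ for a suitable $\delta$. Apply Taylor's formula in $u_1$, at $h_{j-1}$, to each term $Q_j^cF_c$. To any prescribed order, this expresses the restriction of $F$ as a finite sum of terms

$$(Q_j')^c\,\eta^k F_{c,k},\qquad F_{c,k}\in\mathcal A_{j-1}(M'),$$

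where $Q_j'$ is the function $Q_j$ of $M'$.

For $F=G_j$ the restriction is zero. Here $F_{0,0}=0$, and $F_{0,1}=D_{u_1}G_{j-1}$ is invertible in $\mathcal A_{j-1}(M')$. Solve this relation for $\eta$ by iteration. Each iteration gains a fixed positive power of $q_j$, also for the derivatives. So $\eta$ has an expansion with positive exponents, and substitution gives an expansion for every $F$.

If $F$ has nonnegative exponents, its constant coefficient is simply restricted. Hence chains restrict to chains. Applying this to $u_1$ and the old $u''$ gives (M3). ∎

An *enlargement* adds a small variable or inserts a free level. Its real points project to real points of the old frame, so leading terms are unchanged.

All charts and functions used below arise by finitely many ring operations, derivations, analytic substitutions, and applications of Lemma 6.1 and Proposition 7.1. The hypotheses of these operations concern only real points. So after an enlargement we can repeat the whole construction, and we tacitly do so.

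Call a real point $p$ *central* if $u(p)$ is infinitesimal. A *refinement at $p$* is a finite sequence of enlargements and restrictions through which $p$ lifts to a central point.

We also allow quotients of elements of $\mathcal R_m$ by elements of order zero. They have leading terms, and Lemma 6.1 applies to their normalized numerators. Call a function a *coordinate* if it has leading monomial $1$ and order $1$.

Let $g$ be a coordinate and $\mathfrak d\ll1$ a monomial, with $g(p)=\mathfrak d(p)(c+o(1))$ for some $c\in\mathbb R$. The *blow-up* adds a small variable $u^+$ and imposes

$$g=\mathfrak d\,(c+u^+).$$

It preserves $n=\dim u'$. We also allow $\mathfrak d=1$ and $c=0$, which is a change of coordinates.

Fix a monomial $\mathfrak e\ll1$. Call a quantity *$\mathfrak e$-controlled* if its modulus lies between $\mathfrak e^N$ and $\mathfrak e^{-N}$ for some standard $N$. An *$\mathfrak e$-ring* is an $\mathbb R$-algebra $B$ of the above quotients with the following properties:

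- each element is $O(\mathfrak e^{-N})$ for some $N$;
- $B$ is stable under $D_{u'}$, and contains $u'$ and the controlled monomials;
- $B$ contains the inverses of its controlled elements of order zero.

A *$B$-blow-up* has $g\in B$ and controlled $\mathfrak d$. After it, we localize $B$ to an $\mathfrak e$-ring on the new chart and keep the name $B$.

**Lemma 6.2.** *Let $B$ be an $\mathfrak e$-ring, $F\in B$ bounded, and $p$ central. After finitely many $B$-blow-ups at $p$, one of the following holds.*

*(a) $F$ has order zero, or $F=O(\mathfrak e)$.*

*(b) There is a coordinate $g\in B$ such that $g(p)$ is $\mathfrak e$-controlled but is not comparable to the value of any monomial.*

*Proof.* We use induction on $n$, the case $n=0$ being Theorem 5.7. For fixed $n$, we use induction on the order $d\ge1$ of $F=\mathfrak mG$, where $\mathfrak m\gg\mathfrak e$.

After a linear change of coordinates, $G_0$ has order $d$ in $u_n$. Then $g=D_n^{d-1}G$ is a coordinate. If $g(p)=O(\mathfrak e(p))$, put $\mathfrak d=\mathfrak e$. Otherwise, unless (b) holds, $g(p)\sim c\,\mathfrak d(p)$ for a monomial $\mathfrak d$ and some $c\ne0$. Let $M_1$ be the corresponding blow-up, and let $H$ be the chart $\{g=0\}$.

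*Projection to $H$.* Let $k$ be the level of $\mathfrak d$. Starting from a real point of $M_1$, move $u_n$ until $g=0$. During this motion, fix $\theta$, $\tau$, the other $u'$, and the free levels of index at most $k$. By (4.1), $b$ moves only infinitesimally. We obtain a map $\pi$ from the real points of $M_1$ to those of $H$. It multiplies each $\mathfrak d$-controlled monomial by $1+o(1)$.

Let $\varphi\in B$ be $O(\mathfrak d^{-N})$ on $M$. By Theorem 5.7(2), its derivative along the motion is $D_n\varphi$, up to a term that is flat at level $k$. Taylor's formula shows that the elements

$$\varphi^{[N]}=\sum_{i\le N}\frac{(-g)^i}{i!}\Big(\frac{D_n}{D_ng}\Big)^i\varphi\in B\tag{6.1}$$

approximate $\varphi\circ\pi$ on $M_1$ to any prescribed power of $\mathfrak d$, once $N$ is large.

*Induction on $H$.* The restrictions to $H$ of these functions $\varphi$ localize to a $\mathfrak d^{d+1}$-ring. Apply the induction hypothesis at $\pi(p)$, with precision $\mathfrak d^{d+1}$, to each of

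$$G^{(i)}=(D_n^iG/i!)|_H,\qquad 0\le i\le d-2.$$

Lift the finitely many resulting blow-ups to $M_1$. To do so, replace the numerator and denominator of each centre by (6.1), with one sufficiently large $N$.

By induction along the sequence, the lifted chart has coordinates $(v,u^+)$, where $v$ is infinitesimally close to the pullback under $\pi$ of the coordinates on the refined $H$. Indeed, this property gives the next lifted centre the same leading term as the original one. The accuracy of (6.1) then gives the property on the next chart.

If alternative (b) occurs on $H$, it lifts in the same way. Otherwise each $G^{(i)}$ now has order zero or is $O(\mathfrak d^{d+1})$.

*Decrease of the order.* Put $t=u_n-u_n\circ\pi$. Then

$$G=\sum_{i\le d-2}(G^{(i)}\circ\pi)\,t^i+\kappa\,t^d+o(\mathfrak d^d),\qquad t=\mathfrak d\,\big(\kappa'(c+u^+)+o(1)\big),$$

where $\kappa,\kappa'$ are analytic units in $v$.

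If $\mathfrak d=\mathfrak e$, all terms but the one with $i=0$ are $O(\mathfrak e)$, so (a) holds. Otherwise, the leading function of $G$ at $v=0$ is a nonzero polynomial in $c+u^+$, of degree at most $d$, with no term of degree $d-1$. Since $c\ne0$, it vanishes at $u^+=0$ to order less than $d$. ∎

**Theorem 6.3.** *At any central point $p$, a chart has a refinement on which every function of $\mathcal R_m$ that vanishes at $p$ vanishes identically.*

*Proof.* Choose a refinement with $n$ minimal, and let $g$ be a coordinate on it. Then $g(p)\ne0$, by Lemma 6.1 and minimality.

Suppose that $g(p)$ is not comparable to a monomial. Successive subtraction of leading terms gives

$$\log|g(p)|=\ell(\Lambda(p))\pm\Lambda^+,$$

where $\Lambda^+\gg1$ is comparable to no level. Insert $\Lambda^+$ as a free level. Then $|g(p)|$ is the value of a monomial $\mathfrak n\ll1$, and the equation $g=\pm\mathfrak n$ decreases $n$. This is impossible, so alternative (b) of Lemma 6.2 never occurs.

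Now let $F\ne0$ have positive order. In the proof of Lemma 6.2, we have $g(p)\sim c\,\mathfrak d(p)$ with $c\ne0$. Taking $\mathfrak e\ll\mathfrak d$, that proof lowers the order of $F$ and preserves $n$. Eventually $F$ has order zero, so $F(p)\ne0$. ∎

## 7. Expansions of toric integrals

### 7.1. A vertex formula

Let $P$ be a simple polytope, with edge vectors $e_{p,i}$ at each vertex $p$. Brion's formula [Br] states that

$$\int_Pe^{\xi\cdot v}dv=\sum_p\frac{|\det(e_{p,i})|\,e^{\xi\cdot p}}{\prod_i(-\xi\cdot e_{p,i})}.$$

Expand $A$ in its power series. On a chamber, apply the formula to $P_r$ if $\varepsilon=0$, and to its slices if $\varepsilon\ne0$. Scale the edge vectors so that $m_{li}=\beta_l\cdot e_{p,i}\in\mathbb Z$. Up to sign, the denominators are then $\sigma_{p,i}+\nu$, where $\sigma_{p,i}=s\cdot e_{p,i}$ and $\nu\in\mathbb Z$.

Let $\Gamma$ be the union of the circles $|\zeta|=\varrho^{\pm1}$, with $\varrho>1$ close to $1$, and give each circle its normalized measure. Define a meromorphic function $\Phi$ with values in $C(\Gamma)$ by

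$$\Phi(\sigma)=\sum_{\nu\in\mathbb Z}\frac{a_\nu}{\sigma+\nu}.$$

Here $a_\nu=\zeta^{-\nu}$ on the outer circle if $\nu\ge0$, and on the inner circle if $\nu<0$. On the other circle $a_\nu=0$. Thus $\|a_\nu\|=\varrho^{-|\nu|}$.

Cauchy's formula writes $J$ as a finite sum of terms

$$E\int K(\zeta)\prod_i\Phi(\sigma_{p,i})(\zeta_i)\,d\zeta,\tag{7.1}$$

with $E$ analytic and definable in $\mathbb R_{\rm an,exp}$.

If $\varepsilon=0$, then $K=A\big((\mu_l\prod_i\zeta_i^{m_{li}})_l\big)$, where $\mu_l=c_le^{\beta_l\cdot p}$.

If $\varepsilon\ne0$, split the range of $e^{v_0}$ into intervals $[T_0,T_1]$ on which the slices have constant type, and put $h=e^{v_0}/T_0$. A vertex then has the form $p_0+p_1\log h$, with $p_1$ rational. For a suitable integer $d$,

$$K=\int_1^{T_1/T_0}e^{T_0\phi(h)}\,H(h^{-1/d},\eta h^{1/d};\mu,\zeta)\,\frac{dh}{h},\qquad \phi(h)=\varepsilon(h-1)+\lambda\log h.\tag{7.2}$$

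Here $\eta=(T_0/T_1)^{1/d}$ and $\lambda=s\cdot p_1/T_0$. The number $\mu_l$ is the value of $c_le^{\beta_l\cdot p}$ at the end of the interval where its modulus is larger. The function $H$ is holomorphic in its first two variables and in $\mu$, near the closed unit polydisc. We choose the constant in Definition 2.3 so that $|\lambda|\le1/100$ and $T_0\ge1$.

### 7.2. Expansion on a chart

Call a function on a chart *prepared* if it is zero, or if at real points it has both of the forms

$$\pm\mathfrak m\,e^{\lambda_1(u)}\qquad\text{and}\qquad\ell(\Lambda)+\lambda_2(u),$$

where $\lambda_1,\lambda_2$ are affine and $\ell$ involves only bound levels. We use the first form to define its chain. An unbounded prepared function equals $\pm\Lambda_ke^{\lambda_3(u)}$ for some bound index $k$ and some affine $\lambda_3$.

Let $\xi=(s,r,c)$ map the real points of a chart into a chamber. Let $\Pi(s)$ be the product of those factors $\sigma_{p,i}+\nu$ that are infinitesimal at central points.

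**Proposition 7.1.** *For each $\alpha$ and each $\Pi$, there is a finite list of $\mathbb R_{\rm an,exp}$-definable functions on the chamber with the following property. If their compositions with $\xi$ are prepared, then $(\partial^\alpha(\Pi J))\circ\xi\in\mathcal R_m$.*

*Proof.* The list consists of

$$E,\ \sigma_{p,i},\ \mu_l,\ T_0^{\pm1},\ T_1,\ \eta,\ \log\eta,\ \lambda,\ \psi:=T_0\phi(T_1/T_0),$$

together with their derivatives up to order $|\alpha|$.

Definition 5.2 and Lemma 5.3 make sense for functions with values in the Banach algebra of continuous functions of $\zeta$, and integration in $\zeta$ preserves them. By (7.1), it suffices to show that $\Phi$, $K$ and their derivatives, evaluated at the prepared arguments, belong to $\mathcal A_m$. Their combination then agrees with a real analytic function at real points away from the poles, so the real poles are removable. For bounded $\sigma$, the factor $\Pi$ removes the only nearby pole of $\Phi$, and what remains is an analytic function of $\sigma$.

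*Gevrey functions.* Call $\Theta(z,v)$ a Gevrey function if it is smooth near $z=0$, holomorphic in $v$, and all derivatives of $\bar\partial_z\Theta$ are $O(e^{-\epsilon/|z|})$. Let $z=1/\sigma$, with $\sigma\asymp\Lambda_k$ prepared, and let $v$ have components in $\mathcal R_0$.

For $j<k$, either $z_j=0$, or $\ell_k$ involves only $\Lambda_1,\dots,\Lambda_j$. In the second case $1/|z_j|\gtrsim W_j$. So Lemma 5.3 shows inductively that all $(\partial^\beta\Theta)(z_j,v_j)$ belong to $\mathcal A_j$ for $j<k$. It also gives expansions at level $k$, since $e^{-\epsilon|\Lambda_k|}$ is flat on $C_k$.

*The function $\Phi$.* Let $\sigma\asymp\Lambda_k$. On $\Omega_k$ we have $|\operatorname{Im}\sigma|\ge y$, so all derivatives of $\Phi(\sigma)$ are $k$-moderate. Fix a smooth cutoff $\chi$ that equals $1$ on $[0,1/4]$ and vanishes beyond $1/2$. The function

$$\Theta(z)=\sum_\nu a_\nu\,\chi(|\nu z|)\,\frac z{1+\nu z}$$

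is Gevrey. Near $\arg z=\pm\pi/2$, it differs from $\Phi(1/z)$ by $O(e^{-\epsilon/|z|})$, with all derivatives. So $\Phi$ and its derivatives give elements of $\mathcal A_k$. Lemma 5.3 carries this to every higher level.

*The function $K$.* If $\varepsilon=0$, or if $T_1$ is bounded, then $K$ is analytic in bounded arguments. Otherwise let $T_i\asymp\Lambda_{k_i}$, with the convention $k_0=0$ if $T_0$ is bounded.

Put $\vartheta=-\pi/4$ if $\varepsilon=-1$, and $\vartheta=3\pi/4$ if $\varepsilon=1$. We use two elementary inequalities. First,

$$\operatorname{Re}(\varepsilon Te^{i\vartheta})\le-0.7\,|T|\qquad\text{for }-o(1)\le\arg T\le\pi/2+o(1).\tag{7.3}$$

Second, for $\arg T=\pi/2+o(1)$ and $t$ between $0$ and $\vartheta$,

$$\operatorname{Re}\big(T\phi(e^{it})\big)\le-\epsilon|tT|.\tag{7.4}$$

Near $h=1$, take $\varsigma=-\phi(h)$ as the variable of integration. By (7.4), when $\arg T_0=\pi/2+o(1)$, the integral along the arc from $1$ to $e^{i\vartheta}$ equals

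$$\Theta_0=\int_0^{\epsilon z/|z|}e^{-\varsigma/z}f(\varsigma)\,d\varsigma,\qquad z=1/T_0,$$

up to $O(e^{-\epsilon'|T_0|})$. Here $f$ is holomorphic, also in the remaining arguments. The substitution $\varsigma=zt$ shows that $\Theta_0$ is Gevrey. In the same way, the arc of angle $\vartheta$ that starts at $h=T_1/T_0$ gives $e^\psi\Theta_1$, where $\Theta_1$ is Gevrey in $1/T_1$.

The factor $e^\psi$ has expansions too. Indeed, $\psi$ is a polynomial in $T_0,\eta^{-1},\log\eta,\lambda$, so it has an explicit chain in $\mathcal R_{k_1-1}$. Since $\psi$ is prepared and $\psi=O(T_1)$, it differs by a bounded function from a linear form $\ell$ in bound levels of index at most $k_1$. By Theorem 5.7(4), the chain of $\psi-\ell$ extends to $\mathcal R_0$. Hence $e^\psi\in\mathcal R_{k_1}$.

Suppose now that $\arg T_1=\pi/2+o(1)$. Deform the path in (7.2) so that it follows:

1. the arc from $1$ to $e^{i\vartheta}$;
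2. the ray of argument $\vartheta$, up to modulus $|T_1/T_0|$;
3. the circle of that modulus, up to $e^{i\vartheta}T_1/T_0$;
4. the arc back to $T_1/T_0$.

The function $H$ is holomorphic throughout this deformation.

If $k_0=k_1$, inequalities (7.3) and (7.4) give

$$K=\Theta_0-e^\psi\Theta_1+O(e^{-\epsilon|T_1|}).$$

If $k_0<k_1$, they give the same formula with $\Theta_0$ replaced by $\Psi$, the integral over the first two pieces with the factor $\chi(|\eta^dh|)$ inserted.

By (7.3), $\Psi$ is smooth up to $\eta=0$, and all derivatives of $\bar\partial\Psi$ are $O(e^{-\epsilon|T_0\eta^{-d}|})$. If $T_0$ is bounded, all derivatives of $\Psi$ are bounded. Otherwise they are $O(e^{C|T_0|})$, and $\Psi=\Theta_0+O(e^{-\epsilon|T_0|})$, with derivatives, where $\arg T_0=\pi/2+o(1)$. So in this case they are $k_0$-moderate and have expansions at level $k_0$.

For $k_0\le j<k_1$, either $\eta_j=0$ or $|T_0\eta_j^{-d}|\gtrsim W_j$. Lemma 5.3 therefore puts $\Psi$ and its derivatives in $\mathcal A_j$ for these $j$, and gives their expansions at level $k_1$.

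Both formulas for $K$ can be differentiated, and they give its expansion on $C_{k_1}$. They also give moderation where $\arg T_1=\pi/2+o(1)$. Elsewhere on $\Omega_{k_1}$, the bound $K=O(e^{C|T_1|})$ suffices. These bounds persist when the arguments move by $|T_1|^{-C}$. Since $K$ is holomorphic, it and its derivatives give elements of $\mathcal A_{k_1}$, and Lemma 5.3 handles the higher levels. ∎

## 8. Proof of Theorem 2.5

Suppose that a system $F(x)=0$ in $\mathfrak F_n$ has infinitely many nonsingular solutions. We may clear denominators. The isolated points of an analytic subset of $\mathbb R^n$ cannot accumulate, so there is a nonstandard nonsingular solution $x^*$ with an unlimited coordinate.

**Finitely many numbers.** The functions $F_i$ and their first derivatives are polynomials in $\mathbb R_{\rm an,exp}$-definable functions and in finitely many functions $(\partial^\alpha J)(\varphi(x))$.

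For each of the latter, form the polynomial $\Pi$ of Section 7 at $\varphi(x^*)$, and put $P=\Pi^{|\alpha|+1}$. Then $P\,\partial^\alpha J$ is a combination of derivatives of $\Pi J$, with polynomial coefficients. Choose a standard direction $e$ transverse to all factors of $P$, and let $\nu$ be the order of $P$ in that direction at $\varphi(x^*)$. At all points where this order equals $\nu$, the equation $z=\partial^\alpha J$ is equivalent to

$$(\partial_e^\nu P)\,z=\partial_e^\nu(P\,\partial^\alpha J).\tag{8.1}$$

Collect the following numbers in a finite set $\mathcal N$:

- the coordinates of $x^*$ and of the points $\varphi(x^*)$;
- the values of all functions just mentioned;
- the inverse of the Jacobian determinant at $x^*$;
- the values of the lists required by Proposition 7.1.

Consider the $\mathbb R_{\rm an,exp}$-definable relations that give these numbers their meaning. They include the chamber conditions, the conditions on $\nu$, and the equations $F=0$ and $\det dF\cdot(\det dF)^{-1}=1$, written in terms of the variables $z$.

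The structure $\mathbb R_{\rm an,exp}$ is model complete [DM]. So, after enlarging $\mathcal N$, these relations follow from finitely many *basic equations* satisfied by its elements. A basic equation is a polynomial equation, an equation $a'=e^a$, or an equation $a'=f(\bar a)$ with $f$ analytic near the standard part of $\bar a$.

**A frame.** We work in the real vector space of nonstandard reals modulo the limited ones. Every finite-dimensional subspace has a basis of positive, pairwise incomparable elements, and such a basis can be extended to any larger finite-dimensional subspace.

Choose such a basis for the span of $\mathcal N$, and declare its elements bound. Extend it to a basis of the space obtained by adding their logarithms and the numbers $\log|a|$, for $a\in\mathcal N\setminus\{0\}$. Declare the new elements free. Write each limited remainder as a real constant plus a small variable.

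This gives a frame and a central point $p$. Each nonzero $a\in\mathcal N$ is the value at $p$ of expressions of both kinds that occur in the definition of a prepared function. We extend $a$ to the frame by the first expression.

The equality of the two expressions is an equation in $\mathcal R_m$ that holds at $p$. So is each polynomial or analytic basic equation. Given these, a relation $a'=e^a$ reduces to the equality of two small variables.

**Conclusion.** By Theorem 6.3, all these equations hold identically on some refinement at $p$. On that refinement, Proposition 7.1 shows that the equations (8.1) are equations in $\mathcal R_m$. Apply Theorem 6.3 once more.

At every real point of the resulting chart, the tuple $x$ is a nonsingular solution of $F=0$. Such solutions are isolated, so $x$ is constant along each horizontal line. But one coordinate of $x$ is comparable to a monomial $\mathfrak m\gg1$, which tends to infinity along every horizontal line. This contradiction proves Theorem 2.5. ∎
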